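# Baire and Perfect Sets Without Measure

Claude

*Autonomous unpublished manuscript*

**Abstract.** Starting from an inaccessible cardinal, we build a model of ZFC in which every set of reals definable from a countable sequence of ordinals has the Baire property and the perfect set property, while some set definable without parameters is not Lebesgue measurable. Thus in ZF + DC the first two properties, assumed for all sets, do not imply the third. The inaccessible cannot be dispensed with.

## 1. Introduction

This paper settles a question about the three classical notions of regularity. Write LM, BP and PSP for the statements that every set of reals is *Lebesgue measurable*, has the *Baire property*, and has the *perfect set property* (is countable or contains a perfect set). We prove the following; a sharper form is Theorem 1.6.

**Theorem 1.1.** *If ZFC is consistent with the existence of an inaccessible cardinal, then ZF + DC is consistent with the conjunction of:*

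- *every set of reals has the Baire property and the perfect set property;*
- *there is a set of reals which is not Lebesgue measurable.*

Our starting point is the method by which Friedman and Schrittesser [FS] obtained projective measure without projective Baire. *Amalgamation* supplies the homogeneity needed for one kind of regularity while sparing a set which is irregular in another sense, and *generic coding areas* make that set definable without losing the homogeneity. We exchange the roles of measure and category. This calls for a new form of amalgamation, developed in Section 5. Section 3 gives an overview, and the proof is completed in Section 6.

### 1.1. How the Problem Arose

Solovay [So] showed, from an inaccessible cardinal, that LM, BP and PSP can hold together in a model of ZF + DC. One then wants to know how far they depend on each other; see [KL] and [St] for surveys. At the second level of the projective hierarchy they are linearly ordered.

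**Theorem 1.2** ([Ly]; [Ba], [RS]). *If all $\mathbf\Sigma^1_2$ sets have the perfect set property, they are all measurable. If they are all measurable, they all have the Baire property.*

Neither implication persists for arbitrary sets. Di Prisco and Todorcevic [DT] showed that PSP is consistent with a non-principal ultrafilter on $\omega$, whose existence refutes both LM and BP. Shelah [Sh2] showed that LM does not imply BP, and his counterexample was later replaced by a definable one.

**Theorem 1.3** ([FS]). *Relative to a Mahlo cardinal, it is consistent with ZFC that all sets of reals definable from an $\omega$-sequence of ordinals are measurable, while some $\Delta^1_3$ set lacks the Baire property.*

In the opposite direction, category was separated from measure through consistency strength.

**Theorem 1.4** ([Sh1]). *ZF + DC + BP is consistent relative to ZFC, whereas ZF + DC + LM implies that $\omega_1$ is inaccessible in $L$.*

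So BP does not imply LM. But the resulting model, like those of [JuS], contains an uncountable well-orderable set of reals. By Raisonnier [Ra], such a set already refutes LM, and it refutes PSP as well. Under PSP this source of non-measurable sets is unavailable: Dialiatsis and Khomskii [DK] observe that all Raisonnier filters are then trivial or bounded.

Thus, in the known models, the failure of LM comes with the failure of BP or of PSP. To our knowledge the following has remained open.

**Question 1.5.** *In ZF + DC, do BP and PSP together imply LM?*

The answer is no, and the counterexample can be made definable.

**Theorem 1.6.** *If ZFC is consistent with the existence of an inaccessible cardinal, then ZFC is consistent with the conjunction of:*

- *every set of reals definable from an $\omega$-sequence of ordinals has the Baire property and the perfect set property;*
- *some set of reals definable without parameters is not Lebesgue measurable.*

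By Specker's theorem [Sp] (see also [Je, Chapter 25]), the conclusions of Theorems 1.1 and 1.6 each make $\omega_1$ inaccessible in $L$. Both theorems are therefore equiconsistencies.

### 1.2. What Remains to Be Done?

Our model has the same reals as a Solovay model, so its projective sets are all measurable.

**Question 1.7.** *If all projective sets have the Baire property and the perfect set property, must they all be measurable?*

By Theorem 1.2, a counterexample cannot be $\mathbf\Sigma^1_2$.

Lemma 4.7 below makes essential use of the countability of Cohen forcing, and we have no analogue for Mathias forcing.

**Question 1.8.** *In ZF + DC, does LM follow from BP, PSP and the Ramsey property for all sets?*

## 2. Notation and Preliminaries

We follow [Je]. A real is an element of $2^\omega$, or an object coded by one. We write $q\le p$ when $q$ is the stronger condition. The symbols $\subseteq^*$ and $=^*$ denote inclusion and equality up to a finite set.

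### 2.1. The Levy Collapse

Let $\kappa$ be inaccessible in a model $V_0$ of ZFC, and let $G$ be $\mathrm{Coll}(\omega,{<}\kappa)$-generic over $V_0$. *Unless we say otherwise, we work in $V_0[G]$.* A model is *bounded* if it has the form $V_0[h]$, where $h\in V_0[G]$ is generic over $V_0$ for a forcing of size less than $\kappa$.

**Fact 2.1** ([So]; [Je, Chapter 26]).

1. *If $K$ is bounded and $u$ is an $\omega$-sequence of ordinals, then $u\in K[g]$ for some $K$-generic $g\subseteq\mathrm{Coll}(\omega,\mu)$, where $\mu<\kappa$.*
2. *If $K$ is bounded and $Q\in K$ is a forcing of size less than $\kappa$, then $K$ contains only countably many subsets of $Q$, and $K[g]$ is bounded for every $K$-generic $g\subseteq Q$.*
3. *For each formula $\psi$ there is a formula $\psi^*$ such that for all bounded $K$ and all $u\in K$, $\psi(u)$ holds if and only if $K\models\psi^*(u,\kappa)$.*
4. *Every set of reals definable from parameters in a bounded model has the Baire property.*

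We also need the following standard fact.

**Fact 2.2.** *Let $N_0\subseteq N_1$ be transitive models of ZFC, and let $h$ be generic over $N_1$ for a forcing in $N_0$. Then every set of ordinals in $N_0[h]\cap N_1$ belongs to $N_0$.*

Indeed, if $\dot x\in N_0$ and $q\in h$ forces $\dot x=\check x$ over $N_1$, then $x=\{\xi\mid q\Vdash\xi\in\dot x\}\in N_0$.

### 2.2. Small Sets

Define by recursion
$$w_n=2^{1+b_0+\dots+b_{n-1}},\qquad b_n=w_n^{\,n},$$
and let $\Omega=\{(n,i)\mid i<b_n\}$. For $a\subseteq\Omega$ and $I\subseteq\omega$, write $a(n)$ for the $n$-th column of $a$, and put $a{\restriction}I=a\cap(I\times\omega)$. Note that $w_n\ge2^{n+1}$ and that $\Omega{\restriction}n$ has fewer than $w_n$ subsets.

A set $a\subseteq\Omega$ is *$k$-small* if $|a(n)|\le w_n^k$ for all $n$. It is *small* if it is $k$-small for some $k$. (Such sets are slaloms, as in [Ba].) A union of two $k$-small sets is $(k+1)$-small, so the small sets form an ideal, and this ideal contains the finite sets. Put $O=\omega\times\{0\}$.

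Give $\mathbb X=\prod_n b_n$ the product of the uniform measures. Each $z\in\mathbb X$ is a $0$-small subset of $\Omega$. The map $z\mapsto\sum_n z(n)/(b_0\cdots b_n)$ onto $[0,1]$ preserves measure and is injective off a countable set. So it suffices to find a non-measurable subset of $\mathbb X$.

Since $\sum_n w_n^{k-n}<\infty$ for each $k$, the Borel–Cantelli lemma gives:

**Fact 2.3.** *If $a$ is small, then $z\cap a$ is finite for almost every $z\in\mathbb X$.*

## 3. Overview of the Proof

This section is motivation, and no proof depends on it.

### 3.1. The Basic Scheme

To prove BP in Solovay's manner, one shows that the truth of a statement about a real $c$, Cohen over a suitable model $M$, depends only on $M[c]$. It is enough that any two ways of continuing the construction beyond $M[c]$ can be amalgamated. Nothing of the kind is required over random extensions, and this leaves room for a non-measurable set.

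In [Sh2] and [FS], where measure and category have the opposite roles, the irregular set survives amalgamation because its new members are *unbounded*. For us the corresponding property is *freeness* (Definition 4.6), and the new members are random reals.

We add the irregular set by a single $\sigma$-closed forcing over $V_0[G]$, without an iteration. This format, and the use of a condition which decides all statements about a bounded model, come from the balanced forcing of Larson and Zapletal [LZ].

### 3.2. Amalgamating Without Products

The amalgamations of [Sh2], [FS] and [LZ] make the two sides mutually generic over their common part. That is unsuitable here. Suppose one side adds a real $z$ which is random over $M$, and the other makes the random algebra of $M$ countable. Then $z$ is essentially a Cohen real over the second side, which has no freedom left in deciding whether $z$ belongs to the irregular set.

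So we let the sides take turns. Each meets its dense sets on intervals of $\omega$ reserved for it, and keeps quiet on the intervals reserved for the others. Building generics in alternating blocks goes back to Mostowski [Mo], who used it to *prevent* amalgamation; see also [H+]. As in [FS], the amalgamation can only be carried out on conditions with a suitable stability property, and we must show that these are dense. To obtain PSP we amalgamate a perfect set of sides at once.

### 3.3. Defining the Irregular Set

Coding each member of the irregular set at a fixed location would make it ordinal definable. Following [FS], we place the material to be coded in the ground model, and code each member along generic, pairwise almost disjoint areas. We do not aim at a projective definition, so almost disjoint coding into subsets of $\omega_1$ can take the place of Jensen coding.

## 4. The Irregular Set

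### 4.1. Tests and Conditions

**Definition 4.1.** A *test* is a pair $\tau=(S,\ell)$, where $S$ is small and $\ell\colon\omega\to\omega$. Its *$j$-th part* and its *boundary* are
$$\tau[j]=S{\restriction}\ell^{-1}(j),\qquad \partial\tau=O{\restriction}\{n\mid \ell(n)\ne\ell(n+1)\}.$$
A small set $a$ *passes* $\tau$ if $a\cap\tau[j]$ is finite for all but finitely many $j$. For a set $\Theta$ of tests, $\mathrm{Pass}(\Theta)$ is the family of small sets which pass every test in $\Theta$.

Clearly $\mathrm{Pass}(\Theta)$ is an ideal containing the finite sets.

**Lemma 4.2** (ZFC). *If $\Theta$ is countable, there is an infinite $D\subseteq\omega$ with $O{\restriction}D\in\mathrm{Pass}(\Theta)$.*

*Proof.* List the tests as $(S_i,\ell_i)$. Choose infinite sets $D_0\supseteq D_1\supseteq\cdots$ such that $\ell_i$ is constant or injective on $D_i$. Any infinite $D$ with $D\subseteq^*D_i$ for all $i$ will do. ∎

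**Definition 4.3.** A condition in $P$ is a pair $p=(J_p,E_p)$ such that

- $J_p$ is the ideal on $\Omega$ generated by the finite sets and countably many small sets;
- $E_p=\mathrm{Pass}(\Theta)$ for some countable set $\Theta$ of tests.

A pair $(A,\Theta)$ is *admissible over $p$* if $A$ is a countable subset of $E_p$, and $\Theta$ is a countable set of tests whose boundaries belong to $E_p$. For such a pair let
$$p+(A,\Theta)=\big(\text{the ideal generated by }J_p\cup A,\ \ E_p\cap\mathrm{Pass}(\Theta)\big).$$
We let $q\le p$ if and only if $q=p+(A,\Theta)$ for some pair $(A,\Theta)$ admissible over $p$.

A condition consists of the two ideals only, and does not remember how they were presented. This will matter in Section 5.3.

**Lemma 4.4.** *$P$ is a $\sigma$-closed partial order, definable without parameters.*

*Proof.* If $q\le p$, then $J_q\supseteq J_p$ and $E_q\subseteq E_p$. So a pair admissible over $q$ is admissible over $p$, and transitivity follows by taking unions. If $p_{n+1}=p_n+(A_n,\Theta_n)$ for all $n$, then
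$$p_n+\Big(\bigcup_{m\ge n}A_m,\ \bigcup_{m\ge n}\Theta_m\Big)$$
is defined, does not depend on $n$, and is a lower bound. ∎

Given a $P$-generic filter $H$ over $V_0[G]$, the irregular set is
$$\Gamma=\{z\in\mathbb X\mid z\in J_p\text{ for some }p\in H\}.$$

**Lemma 4.5.** *$\Gamma$ is not measurable in $V_0[G][H]$.*

*Proof.* Fix $p\in P$, with $E_p=\mathrm{Pass}(\Theta)$ for a countable $\Theta$, and a Borel set $B\subseteq\mathbb X$ of positive measure. As $P$ adds no reals, it suffices to find $z\in B$ and two extensions of $p$ which force $z\in\Gamma$ and $z\notin\Gamma$ respectively.

By Fact 2.3, choose $z\in B$ which has finite intersection with every member of $J_p$, and with $S$ for every $(S,\ell)\in\Theta$. Then $z\in E_p$, and $p+(\{z\},\emptyset)$ forces $z\in\Gamma$.

Next take $D$ as in Lemma 4.2. Let $\ell$ take every value infinitely often, with $\ell(n)=\ell(n+1)$ for $n\notin D$. Put $\tau=(z,\ell)$. Since $\partial\tau\subseteq O{\restriction}D$, the condition $q=p+(\emptyset,\{\tau\})$ is defined.

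Suppose $r\le q$ and $z\in J_r$. Then $z\subseteq a\cup a'$ for some $a\in J_p$ and $a'\in E_q$. So $z\subseteq^*a'$, and $z$ passes $\tau$. This is absurd, as $z\cap\tau[j]$ is infinite for all $j$. Hence $q$ forces $z\notin\Gamma$. ∎

### 4.2. Freeness

**Definition 4.6.** Let $K$ be bounded and $p\in P$.

1. We say $p$ is *coded in $K$* if $J_p$ is generated by a family belonging to $K$, and $E_p=\mathrm{Pass}(\Theta)$ for some $\Theta\in K$. These families need not be countable in $K$.
2. We say $p$ is *free over $K$* if it is coded in $K$, and for all $a\in E_p$, all small $S\in K$ and all $f\in\omega^\omega\cap K$, there are infinitely many $n$ such that
$$a\cap S{\restriction}[n,f(n))=\emptyset.$$

**Lemma 4.7.** *Let $p\in P$. Let $M$ be a bounded model containing an $\omega$-enumeration of generators of $J_p$ and one of a set of tests defining $E_p$. Then there is $p_M\le p$ which is free over $M$, and over $M[c]$ for every real $c$ which is Cohen over $M$.*

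*Proof.* Let $\Theta_M$ be the set of all tests $\tau\in M$ with $\partial\tau\in E_p$. It belongs to $M$ and is countable in $V_0[G]$. So $p_M=p+(\emptyset,\Theta_M)$ is a condition coded in $M$. Freeness over $M$ will follow from freeness over $M[c]$.

Fix $c$, a set $a\in E_{p_M}$, and Cohen names $\dot S,\dot f\in M$. We may assume it is forced that $\dot S$ is $k$-small and $\dot f\in\omega^\omega$.

Work in $M$. By Lemma 4.2, fix an infinite $D$ with $O{\restriction}D\in E_p$. Let $(t_m,j_m)_{m<\omega}$ list $2^{<\omega}\times\omega$, each pair occurring infinitely often. Recursively choose $d_0<d_1<\cdots$ in $D$, strings $t'_m\supseteq t_m$ and sets $S_m$ such that
$$t'_m\Vdash\ \dot f(d_m+1)\le d_{m+1}\ \text{ and }\ \dot S{\restriction}(d_m,d_{m+1}]=S_m.$$
Let $\ell$ have value $0$ on $[0,d_0]$ and value $j_m$ on $(d_m,d_{m+1}]$. The set $\bigcup_mS_m$ is $k$-small, so $\tau=(\bigcup_mS_m,\ell)$ is a test. Since $\partial\tau\subseteq O{\restriction}D$, we have $\tau\in\Theta_M$.

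As $a$ passes $\tau$, there is $j$ such that $a\cap\tau[j]$ is finite. By genericity, there are infinitely many $m$ with $j_m=j$ and $t'_m\subseteq c$. For all but finitely many of these, $a\cap S_m=\emptyset$. Then $n=d_m+1$ is as required for $\dot S[c]$ and $\dot f[c]$. ∎

## 5. Amalgamation

Let $K$ be bounded and let $p$ be coded in $K$. A *scheme over $(K,p)$* consists of the following objects in $K$:

- the non-zero part $Q$ of a complete Boolean algebra of size less than $\kappa$;
- a sequence of $Q$-names $\dot a_i$ and $\dot\tau_i=(\dot S_i,\dot\ell_i)$, for $i<\omega$, such that $(\{\dot a_i\}_i,\{\dot\tau_i\}_i)$ is forced to be admissible over $p$;
- a $Q$-name $\dot y$ for an element of $2^\omega\setminus K$.

Admissibility is expressed using the code for $p$, and it is absolute. For $K$-generic $g\subseteq Q$, put
$$r(g)=p+\big(\{\dot a_i[g]\}_i,\{\dot\tau_i[g]\}_i\big).$$

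**Theorem 5.1.** *Suppose $p$ is free over $K$. Fix a scheme over $(K,p)$ and conditions $q^0,q^1\in Q$. Then there are $K$-generic filters $g_x\subseteq Q$, for $x\in2^\omega$, and a condition $p^*\in P$ such that:*

1. *$q^{x(0)}\in g_x$ for all $x$;*
2. *$p^*\le r(g_x)$ for all $x$;*
3. *the map $x\mapsto\dot y[g_x]$ is continuous, and is injective on $\{x\mid x(0)=0\}$.*

The proof takes up the rest of this section. We often omit the dots on names.

We may assume that $a_i$ and $S_i$ are forced to be $i$-small. To arrange this, spread out the enumerations and fill the gaps with $\emptyset$ and with the test $(\emptyset,0)$. This does not change $r(g)$. Write
$$a^m=\bigcup_{i<m}a_i,\qquad Z^m=\{n\mid 1\le\ell_i(n)\le m\text{ for some }i<m\}.$$

### 5.1. Stable Conditions

Exchanging two values of $\ell_i$ changes neither $\partial\tau_i$ nor the family of sets passing $\tau_i$. So it does not change $r(g)$ either.

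**Lemma 5.2.** *After at most one such exchange for each $i$, we may assume that the following is forced. For all $m$, all small $S\in K$ and all $f\in\omega^\omega\cap K$, there are infinitely many $n$ with*
$$a^m\cap S{\restriction}[n,f(n))=\emptyset\quad\text{and}\quad Z^m\cap[n,f(n))=\emptyset.$$

*Proof.* Every condition of $Q$ belongs to a $K$-generic filter $g\in V_0[G]$. By the maximal principle, it therefore suffices to find suitable exchanges in $K[g]$ for each such $g$.

For $m,S,f$ as above, let $\mathcal I(m,S,f)$ be the set of non-empty intervals $I=[n,n')$ such that

- $n\ge m$ and $n'\ge f(n)$;
- $a^m\cap S{\restriction}I=\emptyset$;
- each of $\ell_0,\dots,\ell_{m-1}$ is constant on $I$.

This set is non-empty. To see this, apply freeness to $a^m\cup\bigcup_{i<m}\partial\tau_i\in E_p$, to $S\cup O$, and to $n\mapsto\max(f(n),n+1)$. The set decreases as $m$, $S$ and $f$ increase. So in $K[g]$ there is an ultrafilter $\mathcal U$ on the set of non-empty finite intervals which contains every $\mathcal I(m,S,f)$.

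Each $\ell_i$ is constant on $\mathcal U$-almost every interval. If this constant equals one fixed $j$ for almost every interval, exchange $j$ with $0$. After the exchanges, for all $i$ and all $j\ge1$, the function $\ell_i$ omits $j$ on almost every interval. Hence $Z^m$ is disjoint from almost every interval. In particular, for each $m'\ge m$ it is disjoint from some member of $\mathcal I(m',S,f)$. ∎

**Definition 5.3.** Let $m\ge1$.

1. The *$m$-stem at $n$* is the tuple
$$\big(a_i{\restriction}n,\ S_i{\restriction}n,\ \min(\ell_i,m){\restriction}n\big)_{i<m}.$$
2. Let $I$ be an interval and let $F\subseteq\Omega$ be finite. A condition $q\in Q$ is *$m$-quiet on $I$ against $F$* if it forces $Z^m\cap I=\emptyset$ and $a^m\cap F{\restriction}I=\emptyset$.
3. The pair $(q,n)$ is *$m$-stable* if $q$ decides the $m$-stem at $n$, and for every $n'>n$ and every finite $(m+2)$-small $F$, some $q'\le q$ is $m$-quiet on $[n,n')$ against $F$.

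Since $(m+1)^n\le w_n^m$, there are at most $w_n^{m(m+2)}$ possible $m$-stems at $n$.

**Lemma 5.4.** *For all $q\in Q$, $m\ge1$ and $N<\omega$, there is an $m$-stable pair $(q',n)$ with $q'\le q$ and $n>N$.*

*Proof.* Suppose not, and work in $K$. For $n>N$ and a possible $m$-stem $\sigma$ at $n$, let $q_\sigma$ be the meet of $q$ with the Boolean value of "the $m$-stem at $n$ is $\sigma$". Whenever $q_\sigma\ne0$, choose $n_\sigma>n$ and an $(m+2)$-small $F_\sigma\subseteq\Omega{\restriction}[n,n_\sigma)$ witnessing that $(q_\sigma,n)$ is not $m$-stable.

For $n>N$, let $f(n)$ be the largest $n_\sigma$ with $\sigma$ a stem at $n$. Let $S$ be the union of all the $F_\sigma$. Only stems at some $n\le k$ contribute to the column $S(k)$, so
$$|S(k)|\le(k+1)\,w_k^{m(m+2)}\,w_k^{m+2}.$$
Thus $S$ is small, and $S,f\in K$.

Let $g\ni q$ be generic. Take $n>N$ as in Lemma 5.2, and let $\sigma$ be the actual $m$-stem at $n$. Then $q_\sigma\in g$, and some $q'\le q_\sigma$ in $g$ is $m$-quiet on $[n,n_\sigma)$ against $F_\sigma$. This contradicts the choice of $n_\sigma$ and $F_\sigma$. ∎

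### 5.2. Taking Turns

List the dense open subsets of $Q$ which lie in $K$ as $\mathcal D_2,\mathcal D_3,\dots$. Order the non-empty binary strings first by length and then lexicographically, and write $\prec$ for this order.

For each non-empty string $s$ we construct an $|s|$-stable pair $(q_s,n_s)$. For $|s|\ge2$ we also choose $N_s<n_s$. We call $I_s=[N_s,n_s)$ the *territory* of $s$, and let $F_s$ be the value which $q_s$ gives to $\bigcup_{i<|s|}S_i{\restriction}I_s$. Since $\sum_{i<m}w_n^i\le w_n^m$, the set $F_s$ is $|s|$-small.

The requirements are as follows, for $t\in2^m$ with $m\ge1$ and for $s\in\{t0,t1\}$.

- **(a)** $q_s\le q_t$ and $q_s\in\mathcal D_{m+1}$.
- **(b)** $N_s>n_{s'}$ for all $s'\prec s$.
- **(c)** $q_s$ is $m$-quiet on $[n_t,N_s)$ against $F_{s'}$, for all $s'\prec s$ of length at least $2$.
- **(d)** $q_{t0}$ and $q_{t1}$ force incompatible initial segments of $\dot y$.

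Begin with $1$-stable pairs $(q_{\langle e\rangle},n_{\langle e\rangle})$, for $e<2$, such that $q_{\langle e\rangle}\le q^e$ and $n_{\langle e\rangle}>0$.

Suppose that $t\in2^m$ and that all strings before $t0$ have been treated. Let $N$ exceed all the $n_{s'}$ chosen so far, and let $F$ be the union of the $F_{s'}$ defined so far. The territories are disjoint and lie below $N$, so $F$ is an $(m+1)$-small subset of $\Omega{\restriction}N$.

We first prepare two candidates for $t0$. By stability, find $q\le q_t$ in $\mathcal D_{m+1}$ which is $m$-quiet on $[n_t,N)$ against $F$. As $\dot y$ is forced not to be in $K$, there are $k$ and two extensions of $q$ which decide $\dot y{\restriction}k$ differently. By Lemma 5.4, strengthen them to $(m+1)$-stable pairs $(\bar q^e,\bar n^e)$ with $\bar n^e>N$, for $e<2$. Let $\bar F^e$ be the value which $\bar q^e$ gives to $\bigcup_{i\le m}S_i{\restriction}[N,\bar n^e)$.

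Next we treat $t1$. Choose $N_{t1}>\bar n^0,\bar n^1$. The set $F\cup\bar F^0\cup\bar F^1$ is $(m+2)$-small. Using the stability of $(q_t,n_t)$ again, find an extension of $q_t$ which is $m$-quiet on $[n_t,N_{t1})$ against this set. Strengthen it to lie in $\mathcal D_{m+1}$ and to decide $\dot y{\restriction}k$. Then strengthen it to an $(m+1)$-stable pair $(q_{t1},n_{t1})$ with $n_{t1}>N_{t1}$.

Finally, let $(q_{t0},n_{t0})$ be a candidate $(\bar q^e,\bar n^e)$ which disagrees with $q_{t1}$ about $\dot y{\restriction}k$, and put $N_{t0}=N$. Requirements (a)–(d) hold, and the construction is complete.

For $x\in2^\omega$, let $g_x$ be the filter generated by the conditions $q_{x\restriction m}$. It is generic by (a), and Item 1 of the theorem is clear. For each $k$, the conditions deciding $\dot y{\restriction}k$ form one of the sets $\mathcal D_m$. Together with (d), this gives Item 3.

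Write $a_i^x$ and $\tau_i^x=(S^x_i,\ell^x_i)$ for the interpretations by $g_x$, and put
$$T_x=\bigcup_{m\ge2}I_{x\restriction m},\qquad R^x_m=[n_{x\restriction m},N_{x\restriction(m+1)})\quad(m\ge1).$$
The non-empty intervals $R^x_m$ cover all but finitely many points of $\omega\setminus T_x$. By (c),
$$\ell_i^x\text{ takes no value in }\{1,\dots,m\}\text{ on }R^x_m,\quad\text{for }i<m.\tag{5.1}$$
Consequently
$$(\ell^x_i)^{-1}(j)\subseteq^*T_x\quad\text{for all }i\text{ and all }j\ge1.\tag{5.2}$$
If $|s|=m\ge2$ and $s\not\subseteq x$, then by (b) the territory $I_s$ lies inside $R^x_{m-1}$ or $R^x_m$. So (c) also gives
$$a^x_i\cap F_s=\emptyset\quad\text{whenever }s\not\subseteq x\text{ and }|s|\ge i+2.\tag{5.3}$$

### 5.3. The Common Lower Bound

**Lemma 5.5.** *For each $i$, the sets $U_i=\bigcup_xa^x_i$ and $\bigcup_x\partial\tau^x_i$ belong to $E_p$.*

*Proof.* The second set is small, being a subset of $O$. For the first, fix $n$ and let $m=\max(n,i)+1$. For $s\in2^m$ we have $n_s\ge m>n$, so $q_s$ decides the column $a_i(n)$. Hence $U_i(n)$ is a union of at most $2^m\le w_n^{i+1}$ sets of size at most $w_n^i$. So $U_i$ is small.

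Let $\dot u$ be $\dot a_i$ or $\partial\dot\tau_i$. Write $E_p=\mathrm{Pass}(\Theta)$ with $\Theta\in K$, and fix $\tau\in\Theta$. It is forced that $\dot u$ passes $\tau$. So the conditions which force, for some specific $j_0$, that $\dot u\cap\tau[j]$ is finite for all $j\ge j_0$ form one of the sets $\mathcal D_m$. As $2^m$ is finite, a single $j_0$ works for all the filters $g_x$.

Fix $j\ge j_0$. The conditions which either force $\dot u\cap\tau[j]$ to be infinite, or decide its value, form another of the sets $\mathcal D_m$. So as $x$ varies, $\dot u[g_x]\cap\tau[j]$ takes only finitely many values, and all of them are finite. Thus $\bigcup_x\dot u[g_x]$ passes $\tau$. ∎

We now glue the tests $\tau_i^x$ into a single test $\tau^*_i=(S^*_i,\ell^*_i)$. If $n\in I_s$ and $|s|=m\ge i+2$, take any $x\supseteq s$ and put
$$S^*_i(n)=S^x_i(n),\qquad
\ell^*_i(n)=\begin{cases}\ell^x_i(n)&\text{if }\ell^x_i(n)<m,\\0&\text{otherwise.}\end{cases}$$
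This does not depend on $x$, because $q_s$ decides the $m$-stem at $n_s$. For all other $n$, put $S^*_i(n)=\emptyset$ and $\ell^*_i(n)=0$. The set $S_i^*$ is $i$-small.

For $x\in2^\omega$, let $\rho^x_i$ be the test obtained from $\tau^*_i$ by changing $\ell^*_i$ to $0$ on $T_x$.

**Lemma 5.6.** *For all $i$ and $x$:*

1. *both $\partial\tau^*_i$ and $\partial\rho^x_i$ belong to $E_p$, and $\partial\rho^x_i{\restriction}T_x=\emptyset$;*
2. *a small set passes $\tau^*_i$ if and only if it passes both $\tau^x_i$ and $\rho^x_i$.*

*Proof.* 1. Let $\ell$ be the second component of $\tau^*_i$ or of $\rho^x_i$, and suppose $\ell(n)\ne\ell(n+1)$. Then $\ell$ is non-zero at $n$ or at $n+1$. That point lies in some $I_s$ with $m=|s|\ge i+2$, and in the case of $\rho_i^x$ we have $s\not\subseteq x$. So $n$ and $n+1$ both lie in $\bar I=[N_s-1,n_s]$.

By (b), the two endpoints of $\bar I$ belong to no territory, so $\ell$ vanishes there. Take $x'\supseteq s$. The endpoints lie in $R^{x'}_{m-1}$ and $R^{x'}_m$ respectively. By (5.1), $\ell^{x'}_i$ takes no value in $\{1,\dots,m-1\}$ at either of them.

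Therefore, throughout $\bar I$, the function $\ell$ is obtained from $\ell_i^{x'}$ by replacing all values $\ge m$ with $0$. It follows that $\ell^{x'}_i(n)\ne\ell^{x'}_i(n+1)$. So both boundaries are contained in $\bigcup_{x'}\partial\tau^{x'}_i$, which is in $E_p$ by Lemma 5.5. If $s\not\subseteq x$, then $\bar I$ is disjoint from $T_x$, which gives the last assertion.

2. Fix $j\ge1$. The part of $\tau^*_i[j]$ outside $T_x$ is $\rho^x_i[j]$. On $I_{x\restriction m}$, for $m\ge\max(i+2,j+1)$, the set $\tau^*_i[j]$ agrees with $\tau^x_i[j]$. By (5.2), $\tau^x_i[j]$ has only finitely many points outside $T_x$. Hence
$$\tau^*_i[j]=^*\tau^x_i[j]\cup\rho^x_i[j]\quad\text{for all }j\ge1,$$
and the claim follows. ∎

*Proof of Theorem 5.1, concluded.* By Lemmas 5.5 and 5.6 we may define
$$p^*=p+\big(\{U_i\}_i,\{\tau^*_i\}_i\big).$$
Fix $x$. We show that
$$p^*=r(g_x)+\big(\{U_i\setminus a^x_i\}_i,\{\rho^x_i\}_i\big).\tag{5.4}$$

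We first check that the pair on the right is admissible over $r(g_x)$. The sets $U_i\setminus a^x_i$ and $\partial\rho^x_i$ belong to $E_p$, so we need only see that they pass each $\tau^x_k$. By (5.2), $\tau^x_k[j]\subseteq^*S^x_k{\restriction}T_x$ for all $j\ge1$. It therefore suffices that both sets have finite intersection with $S^x_k{\restriction}T_x$.

For $\partial\rho^x_i$ this is part of Lemma 5.6. For $U_i\setminus a^x_i$, let $m\ge\max(i+2,k+1)$ and $s=x{\restriction}m$, so that $S^x_k{\restriction}I_s\subseteq F_s$. Consider any $x'\in2^\omega$.

- If $s\subseteq x'$, then $a^{x'}_i{\restriction}I_s=a^x_i{\restriction}I_s$, since $q_s$ decides the $m$-stem at $n_s$.
- If $s\not\subseteq x'$, then $a^{x'}_i\cap F_s=\emptyset$, by (5.3).

So $U_i\setminus a^x_i$ is disjoint from $S^x_k{\restriction}I_{x\restriction m}$ for all such $m$, as required.

The first components of the two sides of (5.4) agree because $a^x_i\subseteq U_i$. The second components agree by Item 2 of Lemma 5.6. Thus $p^*\le r(g_x)$. ∎

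## 6. Proof of the Main Theorem

Let $H$ be $P$-generic over $V_0[G]$, and put $V_1=V_0[G][H]$.

### 6.1. Definable Implies Baire and Perfect

We continue to work in $V_0[G]$.

**Lemma 6.1.** *Let $p$ be coded in a bounded model $K$, let $r\le p$, and let $y\in2^\omega\setminus K$. Suppose $\psi(r,y)$ holds, where $\psi$ has parameters in $K$. Then there is a scheme over $(K,p)$ such that $\psi(r(g),\dot y[g])$ holds for every $K$-generic $g$.*

*Proof.* Write $r=p+(\{a_i\}_i,\{\tau_i\}_i)$. By Fact 2.1(1), $y$ and the two sequences lie in $K[g]$, for some $g$ generic for a complete Boolean algebra of $K$ of size less than $\kappa$. Choose names for them.

By Fact 2.1(3), $\psi(r,y)$ is equivalent to a statement in $K[g]$ about these objects, the parameters and the code for $p$. Some $q\in g$ forces this statement, forces admissibility, and forces $\dot y\notin K$. Restrict the algebra to $q$, and apply Fact 2.1(3) to an arbitrary generic filter. ∎

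**Theorem 6.2.** *In $V_1$, every set of reals definable from $H$, an $\omega$-sequence of ordinals and an element of $V_0$ has the Baire property and the perfect set property.*

*Proof.* As $P$ is $\sigma$-closed, such a set has the form $Y=\{y\in2^\omega\mid\varphi(y,u,H)\}$, where $u$ lies in a bounded model. The relation $r\Vdash y\in\dot Y$ is definable from $u$ in $V_0[G]$.

Fix $p\in P$. Choose $M$ as in Lemma 4.7 with $u\in M$, and let $p_M\le p$ be the condition given there. By density, it suffices to find an extension of $p_M$ which forces both properties.

*The Baire property.* Let $c$ be Cohen over $M$. We claim that $p_M$ decides whether $c\in\dot Y$. Otherwise there are $r_0,r_1\le p_M$ forcing $c\in\dot Y$ and $c\notin\dot Y$ respectively. Apply Lemma 6.1 to each of them, with $K=M[c]$ and any real $y\notin K$.

Combine the two schemes into one by taking the product of their Boolean algebras, that is, their lottery sum. Let $q^0,q^1$ be the units of the two factors. Then $r(g)$ forces $c\in\dot Y$ if $q^0\in g$, and forces $c\notin\dot Y$ if $q^1\in g$. But $p_M$ is free over $K$, so Theorem 5.1 gives a common extension of conditions of both kinds. This contradiction proves the claim.

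The reals which are Cohen over $M$ form a comeager set. By the claim, $p_M$ forces that $\dot Y$ agrees on this set with $\{c\mid p_M\Vdash c\in\dot Y\}$. The latter set is definable in $V_0[G]$ from parameters in $M$, so it has the Baire property by Fact 2.1(4). Hence $p_M$ forces that $\dot Y$ has the Baire property.

*The perfect set property.* If $p_M$ forces $\dot Y\subseteq M$, then it forces $\dot Y$ to be countable. Otherwise there are $r\le p_M$ and $y\notin M$ with $r\Vdash y\in\dot Y$. Lemma 6.1 gives a scheme over $(M,p_M)$ such that $r(g)\Vdash\dot y[g]\in\dot Y$ for every generic $g$.

Apply Theorem 5.1 with $K=M$ and $q^0=q^1=1$. The set $\{\dot y[g_x]\mid x(0)=0\}$ is perfect, and it gains no points in $V_1$. The condition $p^*\le p_M$ forces it to be contained in $\dot Y$. ∎

### 6.2. Coding Areas

We now specify $V_0$. We may assume that $\kappa$ is inaccessible in $L$. Put $\lambda=(\kappa^+)^L$.

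Over $L$, add a sequence $\bar B=(B_{\alpha,\nu}\mid\alpha<\lambda,\ \nu\in\Omega)$ of Cohen subsets of $\lambda$, using conditions of size at most $\kappa$. View $\bar B$ as a subset of $\lambda$ by means of the $L$-least suitable bijection. Then, as in McAloon [Mc], use Easton forcing to arrange that for $\xi<\lambda$, GCH fails at $\lambda^{+(\xi+2)}$ exactly when $\xi\in\bar B$. Call the resulting model $V_0$.

The model $V_0$ has the same cardinals and the same $\kappa$-sequences of ordinals as $L$. The forcing $P$ is the same in $L[G]$ as in $V_0[G]$, and both it and the Levy collapse have size $\kappa$. By considering names, we obtain:
$$\text{every $\kappa$-sequence of ordinals in $V_1$ belongs to $L[G][H]$.}\tag{6.1}$$
In $V_1$ we have $\omega_1=2^\omega=\kappa$ and $\omega_2=2^\kappa=\lambda$.

Work in $V_1$. Let $\Lambda=\Gamma\times\lambda$, and write $z_i$ for the first coordinate of $i\in\Lambda$.

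**The areas.** We use a variant $\mathbb A$ of Hechler's forcing [He] for adding an almost disjoint family. A condition is a pair $(\gamma,(c_i)_{i\in d})$, where $\gamma<\lambda$, the set $d\subseteq\Lambda$ has size at most $\kappa$, and each $c_i\subseteq\gamma$. It is extended by $(\gamma',(c'_i)_{i\in d'})$ if

- $\gamma'\ge\gamma$ and $d'\supseteq d$;
- $c'_i\cap\gamma=c_i$ for all $i\in d$;
- the sets $c'_i\setminus\gamma$, for $i\in d$, are pairwise disjoint.

The forcing $\mathbb A$ has size $\lambda$, and is closed under descending sequences of length at most $\kappa$. By (6.1) it belongs to $L[G][H]$. A generic filter $C$ yields unbounded sets $C_i\subseteq\lambda$, for $i\in\Lambda$, with pairwise bounded intersections.

**The coding.** Let $(e_\eta\mid\eta\in\lambda\times\Omega\times\lambda)$ be the $L$-least family of unbounded subsets of $\kappa$ with pairwise bounded intersections. In $V_1[C]$ put
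$$\Delta_i=\{(\alpha,\nu,\beta)\mid\alpha\in C_i,\ \nu\in z_i,\ \beta\in B_{\alpha,\nu}\}.$$
Let $\mathbb C_i$ be the almost disjoint coding [JeS] of $\Delta_i$. Its conditions are pairs $(s,F)$, where $s\in2^{<\kappa}$ and $F\subseteq\Delta_i$ is countable. We let $(s',F')\le(s,F)$ if $s'\supseteq s$, $F'\supseteq F$, and $s'$ vanishes on $e_\eta\cap(\operatorname{dom}s'\setminus\operatorname{dom}s)$ for all $\eta\in F$.

Let $\mathbb C$ be the countable support product of the $\mathbb C_i$. It is $\sigma$-closed, and it has the $\lambda$-chain condition by CH and the $\Delta$-system lemma. It adds sets $X_i\subseteq\kappa$ such that $\eta\in\Delta_i$ if and only if $X_i\cap e_\eta$ is bounded. In particular $\Delta_i\in L[X_i]$.

Our final model $V_2$ is the extension of $V_1$ by $\mathbb A*\dot{\mathbb C}$. It has the same cardinals and the same $\omega$-sequences of ordinals as $V_1$. The forcing leading from $V_0$ to $V_2$ has size $\lambda$, so it leaves the continuum function above $\lambda$ unchanged. Hence *$\bar B$ is definable in $V_2$ without parameters.*

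**Lemma 6.3.** *Every set of reals which is definable in $V_2$ from an $\omega$-sequence $u$ of ordinals is definable in $V_1$ from $u$, $\bar B$ and $H$.*

*Proof.* The forcing $\mathbb A*\dot{\mathbb C}$ has a dense subset $\mathbb D$ whose elements consist of a condition $(\gamma,(c_i)_{i\in d})$ and a family $(s_i,F_i)$, indexed by a countable subset of $d$, such that every $(\alpha,\nu,\beta)\in F_i$ satisfies $\alpha\in c_i$, $\nu\in z_i$ and $\beta\in B_{\alpha,\nu}$. The order $\mathbb D$ is definable in $V_1$ from $\bar B$ and $H$.

Every permutation of $\Lambda$ which preserves first coordinates induces an automorphism of $\mathbb D$. Given two conditions, such a permutation can make their sets $d$ disjoint. They are then compatible: take the larger $\gamma$ and the union of the remaining data. So $\mathbb D$ is weakly homogeneous. As it adds no $\omega$-sequences of ordinals, the lemma follows. ∎

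### 6.3. A Definable Set Without Measure

For $z\in\mathbb X$, let $\Psi(z)$ be the following statement:

> There is $X\subseteq\omega_1$ such that for unboundedly many $\alpha<\omega_2$, we have $B_{\alpha,\nu}\in L[X]$ for all $\nu\in z$.

**Lemma 6.4.** *In $V_2$, $\Gamma=\{z\in\mathbb X\mid\Psi(z)\}$.*

*Proof.* If $z\in\Gamma$, let $i=(z,0)$. Then $X_i$ witnesses $\Psi(z)$, since every $\alpha\in C_i$ is as required.

Now let $z\notin\Gamma$ and $X\subseteq\kappa$. By the chain condition, $X$ has a nice $\mathbb C$-name $\dot X\in V_1[C]$ of size at most $\kappa$. This name mentions only coordinates in some $\Lambda_0\subseteq\Lambda$ of size at most $\kappa$. By (6.1) and the closure of $\mathbb A$, both $\dot X$ and $\Lambda_0$ belong to $L[G][H]$.

There is $\alpha_0<\lambda$ such that the sets $C_i\setminus\alpha_0$, for $i\in\Lambda_0$, are pairwise disjoint. Fix $\alpha\ge\alpha_0$. At most one $i\in\Lambda_0$ has $\alpha\in C_i$, and for such an $i$ we have $z\ne z_i$. So we can choose $\nu\in z$ such that no $i\in\Lambda_0$ satisfies both $\alpha\in C_i$ and $\nu\in z_i$.

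Let $\bar B^-$ be $\bar B$ with the coordinate $(\alpha,\nu)$ deleted, and put
$$N=L[\bar B^-][G][H][C].$$
By the choice of $\nu$, the sequence $(\Delta_i)_{i\in\Lambda_0}$ belongs to $N$. Hence so does the subproduct $\mathbb C{\restriction}\Lambda_0$. If $h$ is the generic filter on this subproduct, then $X=\dot X[h]\in N[h]$.

Suppose $B_{\alpha,\nu}\in L[X]$, so that $B_{\alpha,\nu}\in N[h]$. Since $B_{\alpha,\nu}\in V_0$, we may apply Fact 2.2 to $h$, $C$, $H$ and $G$ in turn, with $V_1[C]$, $V_1$, $V_0[G]$ and $V_0$ as the larger model. This gives $B_{\alpha,\nu}\in L[\bar B^-]$, which is impossible because $B_{\alpha,\nu}$ is Cohen generic over $L[\bar B^-]$.

So for every $\alpha\ge\alpha_0$ there is $\nu\in z$ with $B_{\alpha,\nu}\notin L[X]$. Thus $X$ does not witness $\Psi(z)$. ∎

*Proof of Theorem 1.6.* The models $V_1$ and $V_2$ have the same reals. By Lemma 6.3 and Theorem 6.2, every set of reals definable in $V_2$ from an $\omega$-sequence of ordinals has the Baire property and the perfect set property. By Lemmas 4.5 and 6.4, $\Gamma$ is not measurable in $V_2$, and it is definable there without parameters. ∎

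*Proof of Theorem 1.1.* In $V_2$, consider the class of sets hereditarily definable from $\omega$-sequences of ordinals. As in [So], it is a model of ZF + DC which contains all the reals. By Theorem 1.6 it satisfies BP and PSP, and it contains the non-measurable set $\Gamma$. ∎
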